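\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,algorithm,algpseudocode}
\usepackage[round,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Blind Bias Cancellation: Minimax Manifold Fitting under Unknown Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Additive noise of scale $\sigma$ displaces a curved manifold by an amount of order $\sigma^2$. Recent work removes this bias up to order $\sigma^4$ when the noise is isotropic Gaussian. We show that it can be removed to every order without knowing the noise law. Consider a closed $d$-dimensional $C^\beta$ manifold, a sampling density that is only bounded above and below, and any centered noise that is independent of the signal and has enough finite moments. We construct an estimator with Hausdorff error of order
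\[
\Bigl(\frac{\log n}{n}\Bigr)^{\beta/d}
+\Bigl(\frac{\sigma^2\log n}{n}\Bigr)^{\beta/(2\beta+d)}+\sigma^\beta .
\]
It needs neither $\sigma$ nor an initial guess, and it runs in polynomial time when the dimensions and $\beta$ are fixed. For $n\le e^{1/\sigma}$ this rate is minimax, even among estimators that are told the noise law. The method learns its cancellation weights from the data, using the fact that every direction is normal to a closed manifold somewhere. Independence cannot be dropped. For conditionally centered noise we determine the minimax rate for all $n$ and $\sigma\le1$, and its last term is $\sigma^{2\beta/(\beta+1)}$, which exceeds $\sigma^2$ at every smoothness.
\end{abstract}

\section{Introduction}
\label{sec:intro}

We observe $n$ independent copies $Y_1,\dots,Y_n$ of
\begin{equation}\label{eq:model}
Y=X+\xi ,
\end{equation}
where $X$ has an unknown distribution $\mu$ on an unknown closed $d$-dimensional submanifold $\M\subset\R^D$, and $\xi$ is centered noise of scale $\sigma$. We wish to recover $\M$ in the Hausdorff distance $d_H$. The law of $\xi$ is also unknown. It may be anisotropic, skewed, discrete or polynomially tailed, and its coordinates may be dependent.

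\subsection{The Calibration Barrier in Manifold Fitting}

Split the noise at a point of $\M$ into tangent and normal parts $\xi_T$ and $\xi_N$. The normal displacement of $Y$ from $\M$ is
\begin{equation}\label{eq:heuristic}
\xi_N-\tfrac12\mathrm{II}(\xi_T,\xi_T)+O(|\xi|^3),
\end{equation}
where $\mathrm{II}$ is the second fundamental form. The quadratic term does not average out. It produces the bias of order $\sigma^2$ that limits most fitting procedures.

\citet{zhu2026} cancel this bias by combining fits at several bandwidths. They reach error $O(\sigma^4)$ from $n\gtrsim\sigma^{-(d+6)}\log(1/\sigma)$ observations, for uniform sampling on a $C^6$ manifold and given a suitable branch or pilot. Their weights are computed from the isotropic Gaussian law. That assumption matters. The bias in \eqref{eq:heuristic} depends on the \emph{tangential} noise, which is locally confounded with the sampling density. Isotropy equates the tangential variance with the normal variance, which can be observed. Higher orders require all the higher moments as well, and Gaussianity supplies them.

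This raises a basic question. Is accuracy beyond $\sigma^2$ a property of the manifold model, or does it come from assuming a particular noise law?

\subsection{Blind Cancellation: The Normal-Direction Principle}

Our answer rests on one observation. For every vector $t$, the function $\ip t\cdot$ attains its maximum on $\M$, and $t$ is normal to $\M$ at that point. Near that point the data reveal the law of $\ip t\xi$ to first order. Noise that is tangential here is therefore normal somewhere else, and the one-dimensional projections determine the law of $\xi$.

A first-order estimate is not enough, and improving it is circular: locating $\M$ requires the noise law, while measuring the noise requires $\M$. We break the circle as follows. Suppose the zero set of a polynomial map $F$ approximates $\M$ locally, and put $\Phi=\ip tF$. We test the data against a localized version of
\[
e^{i\Phi}-1-i\Phi .
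\]
This function vanishes to second order on $\{F=0\}$. An error in the manifold thus enters its mean \emph{quadratically}, whereas an error in the noise correction at frequency $t$ enters linearly. Alternating between local fitting and a linear program for the correction weights gains a fixed power of the bandwidth in each round. A bounded number of rounds reaches the optimal rate.

\subsection{Main contributions}

\emph{Cancellation to every order under unknown noise.}
Theorem~\ref{thm:main} gives error $O(\sigma^\beta)$ on $C^\beta$ manifolds from $n\gtrsim\sigma^{-(d+2\beta-2)}\log(1/\sigma)$ observations. At $\beta=4$ this is the accuracy and sample size of \citet{zhu2026}. It is obtained without Gaussianity, isotropy, uniform sampling or initialization, and with two fewer derivatives. Table~\ref{tab:compare} compares the guarantees.

\emph{Ignorance of the noise costs only a constant.}
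We prove matching lower bounds for $n\le e^{1/\sigma}$. They hold for a fixed noise law that is revealed to the estimator.

\emph{A true barrier for location-dependent noise.}
If the law of $\xi$ may vary with $X$, even $\sigma^2$ is out of reach. Theorem~\ref{thm:dependent} gives the minimax rate in that model, with the irreducible term $\sigma^{2\beta/(\beta+1)}$.

\begin{table}[ht]
\centering\small
\caption{Accuracy in the small-noise regime. Here $L_\sigma=\log(1/\sigma)$.}
\label{tab:compare}
\begin{tabular}{@{}llcc@{}}
\toprule
Result & Noise & Sample size & Error\\
\midrule
\citet{yao2023} & isotropic Gaussian & $\sigma^{-(d+3)}$ & $\sigma^2L_\sigma$\\
\citet{zhu2026} & isotropic Gaussian & $\sigma^{-(d+6)}L_\sigma$ & $\sigma^4$\\
Theorem~\ref{thm:main} & unknown, independent of $X$ & $\sigma^{-(d+2\beta-2)}L_\sigma$ & $\sigma^\beta$\\
Theorem~\ref{thm:dependent} & unknown, centered given $X$ & $\sigma^{-2(d+\beta-1)/(\beta+1)}L_\sigma$ & $\sigma^{2\beta/(\beta+1)}$\\
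\bottomrule
\end{tabular}
\end{table}

\subsection{Related Work}

For small isotropic Gaussian noise, \citet{fefferman2019}, \citet{yao2023} and \citet{li2026} obtain error $\sigma^2$, up to a logarithm in the second case. Multiscale extrapolation was used by \citet{xia2026} and taken to fourth order by \citet{zhu2026}, who also estimate the scalar $\sigma$. Our use of signed weights to cancel bias follows those papers. We combine translates of a kernel, and the weights are learned. At a fixed Gaussian noise level, \citet{genovese2012} proved a logarithmic lower bound. Our lower bound of order $\sigma^\beta$ adapts their pair of oscillating manifolds.

Without noise the rate is $(\log n/n)^{\beta/d}$ \citep{aamari2019}; \citet{kim2015} showed that the logarithm is needed when $\beta=2$. The upper bound of \citet{aamari2019} for normal noise bounded by $\sigma$ contains an additive term $\sigma$. Rates of regression type are known when the noise is adapted to the manifold: nearly normal to it in \citet{puchkin2022}, and uniform on a tube in \citet{aizenbud2025}. Neither setting covers general additive noise.

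The closest work on unknown additive noise is \citet{capitao2023}, which builds on \citet{gassiat2022}. It treats a fixed noise level, assumes that the noise splits into two independent blocks of coordinates, and obtains logarithmic rates for the support. We assume no such splitting and obtain polynomial rates for small noise. To our knowledge, no rate below $\sigma^2$ was available in this setting.

Several ingredients have precedents elsewhere. Local polynomial regression with a known error law is studied by \citet{delaigle2009}. \citet{schennach2013} identify nonlinear errors-in-variables models with independent errors and no side information. \citet{evdokimov2023} estimate error moments together with a finite-dimensional parameter under small-variance asymptotics. In imaging, \citet{cho2011} recover a blur kernel from its projections across edges of many orientations, which is a relative of our normal-direction principle. We also use median-of-means estimation \citep{lugosi2019} and the selection rule of \citet{lepski1991}.

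\subsection{Outline}

Section~\ref{sec:theory} states the model and the minimax theorems. Section~\ref{sec:estimator} constructs the estimator and states the estimates on which it rests. Section~\ref{sec:conclusion} discusses limitations. Upper bounds are proved in Appendix~\ref{app:upper} and lower bounds in Appendix~\ref{app:lower}.

\section{General Theory for Blind Bias Cancellation}
\label{sec:theory}

Fix integers $1\le d<D$ and $\beta\ge2$, and a number $L\ge1$. Constants $c,C$ depend only on $(D,d,\beta,L)$. We write $\mu\varphi=\int\varphi\,d\mu$, and $\rho$ denotes the law of $Y$.

\begin{assumption}[Geometry and sampling]
\label{ass:geometry}
The support $\M$ of $\mu$ is a compact $d$-dimensional $C^\beta$ submanifold without boundary, contained in $\{|x|\le L\}$.
\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
\item For each $x\in\M$ there is a map $g_x:\{u\in T_x\M:|u|<1/L\}\to N_x\M$ with $g_x(0)=0$, $Dg_x(0)=0$ and $\|D^jg_x\|\le L$ for $2\le j\le\beta$. Its graph $\{x+u+g_x(u)\}$ lies in $\M$ and contains $\{y\in\M:|y-x|<1/L\}$.
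\item The density of $\mu$ with respect to the volume measure of $\M$ lies between $1/L$ and $L$.
\end{enumerate}
\end{assumption}

Let $\mathcal G$ be the class of such measures. By the criterion of \citet[Theorem~4.18]{federer1959}, (A1) implies reach at least $1/(2L)$. We do not assume that $\M$ is connected or that the density is continuous.

\begin{assumption}[Noise]
\label{ass:noise}
Put $q=15(d+1)\beta$ and $p=q+D+1$. We consider two models.
\begin{enumerate}[leftmargin=3em]
\item[(I)] $\xi$ is independent of $X$, $\E\xi=0$ and $\E|\xi|^p\le\sigma^p$.
\item[(C)] $\E[\xi\mid X]=0$ and $\E[|\xi|^p\mid X]\le\sigma^p$ almost surely.
\end{enumerate}
\end{assumption}

Model (I) is contained in model (C). Throughout, $n\ge3$ and $0<\sigma\le1$. The sampling part of the rate is
\[
S_n(\sigma)=\Bigl(\frac{\log n}{n}\Bigr)^{\beta/d}
+\Bigl(\frac{\sigma^2\log n}{n}\Bigr)^{\beta/(2\beta+d)} .
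\]

\subsection{Noise independent of the signal}

\begin{theorem}[Blind minimax recovery]
\label{thm:main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There is an estimator $\widehat{\mathcal P}$, a finite subset of $\{|x|\le L\}$ computed from the sample and $(D,d,\beta,L)$ alone, with the following property. For every $\mu\in\mathcal G$ and every noise satisfying \textup{(I)},
\[
d_H(\widehat{\mathcal P},\M)\le C\{S_n(\sigma)+\sigma^\beta\}
\]
with probability at least $1-n^{-\beta}$, and hence also in expectation. It is computed in at most $n^C$ steps.
\item Suppose $L\ge L_0(d,\beta)$. For each $n$ and $\sigma$ there is a noise law satisfying \textup{(I)} such that every estimator $\widehat\M$, even one that depends on this law, has
\[
\sup_{\mu\in\mathcal G}\E\,d_H(\widehat\M,\M)\ge c\bigl\{S_n(\sigma)+\sigma^\beta\,\mathbf 1\{n\le e^{1/\sigma}\}\bigr\}.
\]
\end{enumerate}
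\end{theorem}

A step is an arithmetic operation or an evaluation of one of a few fixed smooth functions. Comparing the terms of the rate gives the following.

\begin{corollary}[Sample size for accuracy of order $\beta$]
Let $\sigma\le1/2$ and $L\ge L_0$. In model \textup{(I)}, a sample size of order $\sigma^{-(d+2\beta-2)}\log(1/\sigma)$ is necessary and sufficient for worst-case risk $O(\sigma^\beta)$.
\end{corollary}

\begin{remark}[Manifold-valued output]
Choose a member of $\mathcal G$ whose support minimizes the distance to $\widehat{\mathcal P}$ up to an additive $n^{-\beta}$. By the triangle inequality it obeys the same error bound. It is a $C^\beta$ manifold with reach at least $1/(2L)$. We make no claim about the cost of this last projection.
\end{remark}

\subsection{Location-dependent noise}

\begin{theorem}[The barrier without independence]
\label{thm:dependent}
Suppose $L\ge L_0(d,\beta)$. For all $n\ge3$ and $0<\sigma\le1$,
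\[
\inf_{\widehat\M}\ \sup_{\mu\in\mathcal G,\ \textup{(C)}}\E\,d_H(\widehat\M,\M)
\asymp S_n(\sigma)+\sigma^{2\beta/(\beta+1)} .
\]
The upper bound is attained in $n^C$ steps without knowledge of $\sigma$. The last term reflects a failure of identifiability: two manifolds at distance $c\sigma^{2\beta/(\beta+1)}$, with noise bounded by $\sigma$, can produce the same law of $Y$.
\end{theorem}

\section{Construction of the Estimator}
\label{sec:estimator}

We first assume that an upper bound $\sigma$ on the noise scale is given. Appendix~\ref{app:main} removes this assumption. For a large constant $A\ge2$, set
\[
\gamma=\sqrt{\frac{\log n}{n}},\qquad
h=A\max\bigl\{\sigma,\ \gamma^{2/d},\ (\gamma\sigma)^{2/(2\beta+d)}\bigr\},\qquad
H=h^{4/5},\qquad \theta=h^{1/15}.
\]
The final fit uses the scale $h$, and the noise is calibrated at the coarser scale $H$. We have $h^\beta\le CA^\beta\{S_n(\sigma)+\sigma^\beta\}$ and $h\ge1/n$. For every $r\ge h$,
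\begin{equation}\label{eq:scales}
\sigma\le r/A,\qquad \gamma r^{-d/2}\le A^{-1/2},\qquad \gamma\sigma\le h^{\beta+d/2}.
\end{equation}
If a scale used by the procedure exceeds a small constant $r_0$, we output $\{0\}$, and the error bounds are then trivial. We may therefore assume that all scales are small.

Fix a strictly positive Schwartz function $\psi$ on $\R^D$ whose Fourier transform is supported in the unit ball. For example, take $\psi=\phi^2*\phi^2$, where $\phi\ne0$ is a real Schwartz function with spectrum in the ball of radius $1/2$.

The data enter only through estimates $\widehat E\varphi$ of $\rho\varphi$ for a deterministic list of at most $n^C$ functions, specified below. We split the sample into $\lceil C\log n\rceil$ blocks of equal size and take the median of the block means, treating real and imaginary parts separately. Chebyshev's inequality in each block, Hoeffding's inequality across blocks and a union bound show that, with probability at least $1-n^{-2\beta}$,
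\begin{equation}\label{eq:mom}
|\widehat E\varphi-\rho\varphi|\le C\gamma\|\varphi\|_{L^2(\rho)}
\quad\text{for every $\varphi$ in the list.}
\end{equation}
The rest of the analysis is deterministic on this event.

\subsection{Polynomial patches}

A \emph{patch} is a polynomial map
\[
F(y)=N(y-a)-g\bigl(T(y-a)\bigr),
\]
specified by three objects: a center $|a|\le L$; an orthogonal projector $T$ of rank $d$, with $N=I-T$; and a polynomial $g:\operatorname{ran}T\to\operatorname{ran}N$ of degree at most $\beta-1$. We require $g(0)=0$, $Dg(0)=0$ and $\|D^jg(0)\|\le L$. Each $x\in\M$ has a \emph{true patch}, with center $x$, tangent projector $T_x$, and $g$ equal to the Taylor polynomial of $g_x$.

Fix a grid $\mathcal F$ of at most $h^{-C}$ patches such that every patch is within $h^\beta$ of a grid patch in its center, its projector and the coefficients of $F$. A grid patch is \emph{faithful} if it approximates a true patch in this sense. By Taylor's theorem and the boundedness of $\M$, a faithful patch satisfies
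\begin{equation}\label{eq:faithful}
\dist(a,\M)\le h^\beta,\qquad |F(y)|\le C(h^\beta+|y-a|^\beta)\quad(y\in\M).
\end{equation}

Given a scale $r$, write $z=(y-a)/r$ and define the \emph{patch functions}
\[
\varphi_F(y)=\psi(z),\qquad
\varphi_{F,\alpha,i}(y)=\psi(z)\,z^\alpha F_i(y)/r\qquad(|\alpha|\le\beta-1,\ 1\le i\le D).
\]
Let $\ell$ assign a real number to each patch function, and let $\eta>0$. We say that $F$ \emph{passes} $\mathrm{Test}(\ell,r,\eta)$ if
\[
\ell(\varphi_F)\ge c_1r^d
\qquad\text{and}\qquad
|\ell(\varphi_{F,\alpha,i})|\le C_1\eta r^{d-1}\quad\text{for all }\alpha,i .
\]

\begin{lemma}[Patch test]
\label{lem:patch}
For each $C_0$ there are constants $c_1,C_1,C,A_0,r_0$ with the following property. Let $A\ge A_0$, $h\le r\le r_0$ and $r^\beta\le\eta\le r^{5/4}$. Suppose that every patch function at scale $r$ satisfies
\begin{equation}\label{eq:accuracy}
|\ell(\varphi)-\mu\varphi|\le C_0\bigl(\gamma\|\varphi\|_{L^2(\mu)}+\eta r^{d-1}\bigr).
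\end{equation}
Then every faithful patch passes, and every patch that passes satisfies
\[
\dist(a,\M)\le C\eta,\qquad |F(y)|\le C\eta(1+|z|)^\beta\quad(y\in\M).
\]
In particular, the set of passing centers is within Hausdorff distance $C\eta$ of $\M$.
\end{lemma}

In model (C) we simply use $\ell=\widehat E$. In model (I) we replace $\widehat E$ by a corrected mean.

\subsection{Cancellation weights}

Let $w=(w_v)$ be real weights indexed by $v\in\Z^D$ with $|v|\le1/h$. Define
\[
\widehat\mu_w(\varphi)=\widehat E\varphi+\sum_vw_v\,\widehat E\bigl[\varphi(\cdot+hv)-\varphi\bigr].
\]
This is an affine function of $w$. The admissible weights form the polytope
\[
\mathcal W=\Bigl\{w:\ \sum_vw_vv=0,\quad \sum_v|w_v|(1+|v|)^q\le B\sigma/h\Bigr\},
\]
where $B$ is a constant. The bias that the weights leave uncanceled is described by
\[
m_w(\tau)=\Bigl\{1+\sum_vw_v\bigl(e^{i\ip\tau v}-1\bigr)\Bigr\}\,\E e^{i\ip\tau\xi/h}-1,
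\qquad
\delta(w)=\sup_{|\tau|\le1}|m_w(\tau)| .
\]

\begin{lemma}[Oracle weights]
\label{lem:oracle}
There is a constant $B$ such that, for every noise law in model \textup{(I)}, some $w^*\in\mathcal W$ has $\delta(w^*)\le Ch^q$.
\end{lemma}

\begin{lemma}[Accuracy of corrected means]
\label{lem:means}
Assume \textup{(I)} and \eqref{eq:mom}. For every $w\in\mathcal W$ and every patch function $\varphi$,
\[
|\widehat\mu_w(\varphi)-\mu\varphi|\le C\gamma\|\varphi\|_{L^2(\mu)}+
\begin{cases}
Ch^{d-1}\{h^\beta+h\theta^{-1}\delta(w)\}&\text{at scale }h,\\[2pt]
CH^{d-1}\{H^\beta+h\theta\,\delta(w)\}&\text{at scale }H .
\end{cases}
\]
\end{lemma}

It is therefore enough to find weights with $\delta(w)\le\theta h^{\beta-1}$.

\subsection{Learning the weights from normal directions}

For each $F\in\mathcal F$, fix an $h^{\beta-1}$-net $\mathcal T_F$ of $\{t\in\operatorname{ran}N:|t|\le1/h\}$ with at most $h^{-C}$ points. For $t\in\mathcal T_F$ and $z=(y-a)/H$, define the \emph{calibration function}
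\[
\chi_{F,t}(y)=\psi(z)\bigl\{e^{i\Phi(y)}-1-i\Phi(y)\bigr\},\qquad \Phi=\ip tF .
\]
The list in \eqref{eq:mom} consists of the patch functions at the scales used, the calibration functions, and the differences $\varphi(\cdot+hv)-\varphi$ of all of these. For a set $\mathcal A\subset\mathcal F$, consider the linear program
\begin{equation}\label{eq:lp}
\min_{w\in\mathcal W}\ \max_{F\in\mathcal A,\ t\in\mathcal T_F}\
H^{-d}\max\bigl\{|\operatorname{Re}\widehat\mu_w(\chi_{F,t})|,\ |\operatorname{Im}\widehat\mu_w(\chi_{F,t})|\bigr\}.
\end{equation}

\begin{proposition}[Quadratic self-calibration]
\label{prop:calibration}
Assume \textup{(I)} and \eqref{eq:mom}, and let $h$ be sufficiently small. Suppose that $\mathcal A$ contains every faithful patch, and that for some $\omega\le\theta^{1/2}$,
\[
|F(y)|\le\omega h\,(1+|y-a|/H)^\beta\qquad(F\in\mathcal A,\ y\in\M).
\]
Then any $w\in\mathcal W$ that solves \eqref{eq:lp} to within $h^\beta$ satisfies
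\[
\delta(w)\le C\bigl(\omega^2+h^{\beta-9/10}\bigr).
\]
\end{proposition}

The square on $\omega$ makes the alternation in Algorithm~\ref{alg:blind} contract. All rounds use the same sample.

\begin{algorithm}[ht]
\caption{Blind Bias Cancellation}
\label{alg:blind}
\begin{algorithmic}[1]
\Require Observations $Y_1,\dots,Y_n$ and a bound $\sigma$ on the noise scale.
\State Set $w^0=0$ and $K=15\beta-14$.
\For{$k=0,\dots,K-1$}
\State Put $\eta_k=h\theta^{k+1}+H^\beta$.
\State Let $\mathcal A_k$ be the set of patches that pass $\mathrm{Test}(\widehat\mu_{w^k},H,\eta_k)$.
\State Let $w^{k+1}$ solve \eqref{eq:lp} with $\mathcal A=\mathcal A_k$, to within $h^\beta$.
\EndFor
\State \Return the centers of the patches that pass $\mathrm{Test}(\widehat\mu_{w^K},h,h^\beta)$.
\Statex If any of these sets of patches is empty, return $\{0\}$.
\end{algorithmic}
\end{algorithm}

\section{Conclusion}
\label{sec:conclusion}

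Higher-order manifold fitting does not require a noise model. When the noise is independent of the signal, a closed manifold supplies its own calibration, and the minimax rate equals the rate for the least favorable known noise law. When the noise is only conditionally centered, no amount of smoothness or data brings the worst-case error down to $\sigma^2$.

The results have several limits. We have not optimized the number of moments. The constants and the exponent of the running time depend on $D$, so the estimator is not intended for large ambient dimension, and we report no experiments. The calibration argument uses the absence of a boundary. Finally, the term $\sigma^\beta$ in model (I) is shown to be necessary only for $n\le e^{1/\sigma}$. The rate for larger samples remains open.

\appendix
\numberwithin{equation}{section}

\section{Proofs of the Upper Bounds}
\label{app:upper}

The constants are chosen in this order: $B$; the constant $C_0$ supplied by Lemma~\ref{lem:means} or by Appendix~\ref{app:dependent}; the thresholds $c_1,C_1$; then $A$; and finally $r_0$. Constants in Appendices~\ref{app:patch}--\ref{app:calibration} do not depend on $A\ge2$ or on $r_0$.

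Assumption~\ref{ass:geometry} gives $\mu\{y:|y-a|\le r\}\le Cr^d$ for all $a$ and $r$. Summing over dyadic shells yields
\begin{equation}\label{eq:mass}
\int(1+|y-a|/r)^{-d-1}\,d\mu(y)\le Cr^d\qquad(a\in\R^D,\ r>0).
\end{equation}
In the other direction, let $x\in\M$ and $r<1/L$. The graph of $g_x$ over $\{|u|\le r\}$ lies within $2r$ of $x$, and in the coordinate $u$ the measure $\mu$ has density at least $1/L$. We call this the \emph{lower mass bound}.

Every patch function at scale $r\le1$ has the form $\psi(z)P(z)$, where $P$ is a polynomial with bounded degree and coefficients. Put
\[
\mathcal N(\varphi)=\sup_{b\in\R^D}\|\nabla\varphi(\cdot+b)\|_{L^2(\mu)} .
\]
By \eqref{eq:mass}, patch functions satisfy $\|\varphi\|_{L^2(\mu)}\le Cr^{d/2}$ and $\mathcal N(\varphi)\le Cr^{d/2-1}$.

\subsection{Proof of Lemma~\ref{lem:patch}}
\label{app:patch}

By the lower mass bound, we can choose $c_1$ so that $\mu\varphi_F\ge2c_1r^d$ whenever $\dist(a,\M)\le r$. By \eqref{eq:accuracy} and \eqref{eq:scales}, for every patch,
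\begin{equation}\label{eq:masstest}
|\ell(\varphi_F)-\mu\varphi_F|\le C(A^{-1/2}+r^{1/4})r^d\le\tfrac12c_1r^d
\end{equation}
once $A$ is large and $r_0$ is small.

\paragraph*{Faithful patches pass.}
Let $F$ be faithful. The first condition of the test follows from \eqref{eq:masstest}. By \eqref{eq:faithful}, $|\varphi_{F,\alpha,i}|\le Cr^{\beta-1}(1+|z|)^{-d-1}$ on $\M$. Hence \eqref{eq:mass}, \eqref{eq:accuracy} and $r^\beta\le\eta$ give $|\ell(\varphi_{F,\alpha,i})|\le C\eta r^{d-1}$. We take this constant as $C_1$.

\paragraph*{Passing patches fit the manifold.}
Let $F$ pass. Then $\mu\varphi_F\ge c_1r^d/2$ by \eqref{eq:masstest}. The decay of $\psi$ and \eqref{eq:mass} give
\[
\mu\varphi_F\le Cr^d\{1+\dist(a,\M)/r\}^{-1},
\]
so $\dist(a,\M)\le Cr$. Let $x$ be a point of $\M$ nearest to $a$. Then $x-a\in N_x\M$.

Let $Q$ be the Taylor polynomial of degree $\beta-1$ at $0$ of $u\mapsto F(x+u+g_x(u))$. Put
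\[
\kappa=\sup_{|u|\le r}|Q(u)|,\qquad Q^*(y)=Q(T_x(y-x))=Q(rT_xz).
\]
As a polynomial in $z$, $Q^*$ has coefficients bounded by $C\kappa$. For $y\in\M$ we have $|F(y)-Q^*(y)|\le C|y-x|^\beta$. This is Taylor's theorem when $|y-x|<1/L$, and it follows from boundedness otherwise. Thus, on $\M$,
\begin{equation}\label{eq:FQ}
|F-Q^*|\le Cr^\beta(1+|z|)^\beta,\qquad |F|\le C(\kappa+r^\beta)(1+|z|)^\beta .
\end{equation}
It follows that $\|\varphi_{F,\alpha,i}\|_{L^2(\mu)}\le C(\kappa+r^\beta)r^{d/2-1}$. Since $F$ passes, \eqref{eq:accuracy} and \eqref{eq:scales} yield
\[
|\mu\varphi_{F,\alpha,i}|\le Cr^{d-1}(\eta+A^{-1/2}\kappa).
\]
Summing these inequalities against the coefficients of $Q^*$ gives
\[
\int\psi(z)\ip{Q^*}{F}\,d\mu\le C\kappa r^d(\eta+A^{-1/2}\kappa).
\]
On the graph of $g_x$ over $\{|u|\le r\}$, the variable $z$ is bounded, so $\psi(z)\ge c$. The lower mass bound and the equivalence of norms on polynomials give $\int\psi(z)|Q^*|^2\,d\mu\ge c\kappa^2r^d$. By \eqref{eq:FQ}, the left side of the last display is therefore at least $c\kappa^2r^d-C\kappa r^{\beta+d}$. For large $A$ we conclude that $\kappa\le C\eta$. The bound on $|F|$ now follows from \eqref{eq:FQ}.

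\paragraph*{Passing centers are close to the manifold.}
We have $|F(x)|=|Q(0)|\le C\eta$ and $\|DF(x)T_x\|=\|DQ(0)\|\le C\eta/r$. Also $DF(x)=N+O(r)$, because $|x-a|\le Cr$. Hence $\|NT_x\|\le C(r^{1/4}+r)\le1/4$.

The projectors $T$ and $T_x$ have equal rank, so $\|T(I-T_x)\|=\|NT_x\|$. Both norms equal the sine of the largest principal angle. Since $x-a\in N_x\M$, we get $|T(x-a)|\le|x-a|/4$. Therefore
\[
C\eta\ge|F(x)|\ge\tfrac34|x-a|-C|x-a|^2\ge\tfrac12|x-a| .
\]
Finally, every point of $\M$ is within $h^\beta\le\eta$ of the center of a faithful patch. This gives the Hausdorff bound. \qed

\subsection{Proof of Lemma~\ref{lem:oracle}}

Put $f(\tau)=\E e^{i\ip\tau\xi/h}$. For $|\tau|\le2$, centering gives
\[
|f(\tau)-1|\le2\sigma^2/h^2\le\tfrac12,\qquad |\nabla f(\tau)|\le2\sigma^2/h^2 .
\]
The derivatives of order $j\le p$ are bounded by $(\sigma/h)^j$. Let $\phi_0$ be a smooth even cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. The function $s=\phi_0\cdot(1/f-1)$ satisfies $\|s\|_{C^p}\le C\sigma/h$, $s(0)=0$ and $\nabla s(0)=0$.

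Expand $s(\tau)=\sum_{v\in\Z^D}s_ve^{i\ip\tau v}$ on $[-\pi,\pi]^D$. The coefficients are real, because $s(-\tau)=\overline{s(\tau)}$. Moreover,
\[
|s_v|\le C(\sigma/h)(1+|v|)^{-p},\qquad \sum_vs_v=0,\qquad \sum_vs_vv=0 .
\]
Since $p=q+D+1$,
\[
\sum_v|s_v|(1+|v|)^q\le C\sigma/h,\qquad
\sum_{|v|>1/h}|s_v|(1+|v|)\le C(\sigma/h)h^q .
\]
Start from $w^*_v=s_v$ for $|v|\le1/h$. Then add the $j$th coordinate of $\sum_{|v|>1/h}s_vv$ to the weight at the $j$th unit vector. This ensures $\sum_vw_v^*v=0$, so $w^*\in\mathcal W$ for a suitable $B$. We also have
\[
\Bigl|\sum_vw_v^*(e^{i\ip\tau v}-1)-s(\tau)\Bigr|\le Ch^q\qquad(|\tau|\le1).
\]
As $(1+s)f=1$ on the unit ball and $|f|\le1$, it follows that $\delta(w^*)\le Ch^q$. \qed

\subsection{Proof of Lemma~\ref{lem:means}}

Fix $w\in\mathcal W$. The \emph{bias operator} is
\[
\mathcal B_w\varphi(y)=\E\Bigl[\varphi(y+\xi)+\sum_vw_v\{\varphi(y+\xi+hv)-\varphi(y+\xi)\}\Bigr]-\varphi(y).
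\]
It multiplies the exponential $e^{i\ip ty}$ by $m_w(ht)$.

\paragraph*{Stochastic error.}
Independence gives $\|\nabla\varphi(\cdot+b)\|_{L^2(\rho)}\le\mathcal N(\varphi)$ for every $b$. Integrating the gradient along segments, and using independence again, we obtain
\[
\|\varphi\|_{L^2(\rho)}\le\|\varphi\|_{L^2(\mu)}+\sigma\mathcal N(\varphi),\qquad
\|\varphi(\cdot+hv)-\varphi\|_{L^2(\rho)}\le h|v|\,\mathcal N(\varphi).
\]
Since $\sum_v|w_v|h|v|\le B\sigma$, the event \eqref{eq:mom} implies
\begin{equation}\label{eq:transfer}
\bigl|\widehat\mu_w(\varphi)-\mu\varphi-\mu(\mathcal B_w\varphi)\bigr|
\le C\gamma\bigl\{\|\varphi\|_{L^2(\mu)}+\sigma\mathcal N(\varphi)\bigr\}
\end{equation}
for every patch function and every calibration function. This holds for all $w\in\mathcal W$ at once, so $w$ may depend on the data.

\paragraph*{Derivatives of the multiplier.}
The definition of $\mathcal W$ and the moment assumption give
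\begin{equation}\label{eq:mbasic}
m_w(0)=0,\qquad \nabla m_w(0)=0,\qquad \|m_w\|_{C^q(\R^D)}\le C .
\end{equation}
Put $\delta_j=\sup_{|\tau|\le1}\|\nabla^jm_w(\tau)\|$. For $0<s\le1$ and $j<q$, we have the interpolation inequality
\begin{equation}\label{eq:interp}
s^j\delta_j\le C\{\delta(w)+s^q\}.
\end{equation}
Indeed, each point of the closed unit ball lies in a closed ball of radius $s$ contained in it. On that ball, the Taylor polynomial of degree $q-1$ at the point is bounded by $\delta(w)+Cs^q$. The equivalence of norms on polynomials then bounds its coefficients.

\paragraph*{Three bias estimates.}
Let $U(z)=\int e^{i\ip\zeta z}\check U(\zeta)\,d\zeta$ range over a bounded subset of the Schwartz space. Let $\varphi(y)=e^{i\ip t{y-a}}U(z)$, where $z=(y-a)/r$ and $|t|\le1/h$. Then
\[
\mathcal B_w\varphi(y)=e^{i\ip t{y-a}}\int m_w\bigl(ht+\tfrac hr\zeta\bigr)e^{i\ip\zeta z}\check U(\zeta)\,d\zeta .
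\]
For any $C^{d+1}$ function $G$ with polynomially bounded derivatives, integration by parts gives
\begin{equation}\label{eq:parts}
\Bigl|\int G(\zeta)e^{i\ip\zeta z}\check U(\zeta)\,d\zeta\Bigr|
\le C(1+|z|)^{-d-1}\sum_{|\alpha|\le d+1}\int|\partial^\alpha(G\check U)| .
\end{equation}

First let $r=h$, $t=0$ and $U=\psi P$ for a polynomial $P$. Then $\check U$ is supported in the unit ball. Apply \eqref{eq:interp} with $s=\theta^{1/(d+1)}$, for which $s^q=h^\beta$. This gives $\max_{j\le d+1}\delta_j\le C\theta^{-1}\{\delta(w)+h^\beta\}$. By \eqref{eq:parts} and \eqref{eq:mass},
\begin{equation}\label{eq:bias-h}
|\mu(\mathcal B_w\varphi)|\le Ch^d\theta^{-1}\{\delta(w)+h^\beta\}.
\end{equation}

Next let $r=H$, so that $h/H=\theta^3$, and take $G(\zeta)=m_w(ht+\theta^3\zeta)-m_w(ht)$. Expand around $ht$ and use \eqref{eq:mbasic}. Then $G$ and its derivatives up to order $d+1$ are bounded by
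\[
C(1+|\zeta|)^q\Bigl(\sum_{j=j_0}^{q-1}\theta^{3j}\delta_j+\theta^{3q}\Bigr),
\]
where $j_0=1$ in general and $j_0=2$ when $t=0$. By \eqref{eq:interp} with $s=\theta$, and since $\theta^q\le h^\beta$, the expression in parentheses is at most $C\theta^{2j_0}\{\delta(w)+h^\beta\}$. Therefore
\begin{align}
|\mu(\mathcal B_w\varphi)-m_w(ht)\,\mu\varphi|&\le CH^d\theta^2\{\delta(w)+h^\beta\}
&&(|t|\le1/h),\label{eq:bias-wave}\\
|\mu(\mathcal B_w\varphi)|&\le CH^d\theta^4\{\delta(w)+h^\beta\}
&&(t=0).\label{eq:bias-H}
\end{align}

\paragraph*{Conclusion.}
For a patch function at a scale $r\ge h$, \eqref{eq:scales} gives
\[
\gamma\sigma\mathcal N(\varphi)\le C\gamma\sigma r^{d/2-1}\le Ch^\beta r^{d-1}.
\]
Combine \eqref{eq:transfer} with \eqref{eq:bias-h} at scale $h$. At scale $H$, combine it with \eqref{eq:bias-H} and the identity $H\theta^4=h\theta$. \qed

\subsection{Proof of Proposition~\ref{prop:calibration}}
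\label{app:calibration}

Fix $F\in\mathcal A$ and $t\in\mathcal T_F$, and write $z=(y-a)/H$. Since $Nt=t$,
\[
\Phi(y)=\ip t{y-a}-\Phi_0(z),\qquad \Phi_0(z)=\ip t{g(HTz)} .
\]
The real polynomial $\Phi_0$ has no constant or linear term, so its coefficients are at most $CH^2/h\le C$. The coefficients of $\Phi$, as a polynomial in $z$, are at most $CH/h=C\theta^{-3}$. Decompose $\chi_{F,t}=\chi_1-\chi_2$, where
\[
\chi_1=\psi(z)e^{i\Phi}=e^{i\ip t{y-a}}\,\psi(z)e^{-i\Phi_0(z)},\qquad
\chi_2=\psi(z)(1+i\Phi).
\]
The amplitudes $\psi e^{-i\Phi_0}$ and $\theta^3\chi_2$ stay in a bounded subset of the Schwartz space. Apply \eqref{eq:bias-wave} to $\chi_1$ and \eqref{eq:bias-H} to $\theta^3\chi_2$. For every $w\in\mathcal W$ we obtain
\begin{equation}\label{eq:calib-bias}
|\mu(\mathcal B_w\chi_{F,t})-m_w(ht)\,\mu\chi_1|\le CH^d\theta\{\delta(w)+h^\beta\}.
\end{equation}

\paragraph*{The manifold error enters quadratically.}
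On $\M$, the hypothesis gives $|\Phi|\le\omega(1+|z|)^\beta$. Since $|e^{i\Phi}-1-i\Phi|\le\Phi^2/2$,
\[
|\mu\chi_{F,t}|\le C\omega^2H^d,\qquad \|\chi_{F,t}\|_{L^2(\mu)}\le C\omega^2H^{d/2}.
\]
Everywhere in $\R^D$ we have $|\nabla\chi_{F,t}|\le Ch^{-1}(1+|z|)^{-d-1}$, so $\mathcal N(\chi_{F,t})\le Ch^{-1}H^{d/2}$. By \eqref{eq:scales},
\[
H^{-d}\gamma\sigma\mathcal N(\chi_{F,t})\le Ch^{\beta-1}(h/H)^{d/2}\le Ch^{\beta-9/10}.
\]
Put $\mathcal E=\omega^2+h^{\beta-9/10}$ and $J_{F,t}=H^{-d}\mu\chi_1$. Inserting these bounds and \eqref{eq:calib-bias} into \eqref{eq:transfer} gives
\begin{equation}\label{eq:key}
\bigl|H^{-d}\widehat\mu_w(\chi_{F,t})-m_w(ht)J_{F,t}\bigr|\le C\{\mathcal E+\theta\,\delta(w)\}
\qquad(w\in\mathcal W).
\end{equation}
We always have $|J_{F,t}|\le C$. If $F$ is faithful, then $|e^{i\Phi}-1|\le|\Phi|$ and the lower mass bound give $|J_{F,t}|\ge2c_1-C\omega\ge c_1$ for small $h$.

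\paragraph*{The program has a small value.}
Apply \eqref{eq:key} to the weights $w^*$ of Lemma~\ref{lem:oracle}. It shows that the value of \eqref{eq:lp} is at most $C\mathcal E$. The approximate minimizer $w$ therefore satisfies $H^{-d}|\widehat\mu_w(\chi_{F,t})|\le C\mathcal E$ for all $F\in\mathcal A$ and $t\in\mathcal T_F$. Applying \eqref{eq:key} to $w$ now gives
\begin{equation}\label{eq:onnormals}
|m_w(ht)|\le C\{\mathcal E+\theta\,\delta(w)\}\qquad(F\text{ faithful},\ t\in\mathcal T_F).
\end{equation}

\paragraph*{Every frequency is normal somewhere.}
Let $|\tau|\le1$, and let $x$ maximize $\ip\tau\cdot$ on $\M$. Because $\M$ is compact and has no boundary, $x$ exists and $\tau\in N_x\M$. Choose a grid patch $F$ that approximates the true patch at $x$. Then $|N\tau-\tau|\le h^\beta$, so some $t\in\mathcal T_F$ has $|ht-\tau|\le2h^\beta$. By \eqref{eq:mbasic}, $m_w$ is Lipschitz. Hence \eqref{eq:onnormals} holds at $\tau$, with an additional term $Ch^\beta\le C\mathcal E$.

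Taking the supremum over $\tau$ gives $\delta(w)\le C\mathcal E+C\theta\delta(w)$. For small $h$ the last term is absorbed into the left side. \qed

\subsection{Proof of Theorem~\ref{thm:main}(i)}
\label{app:main}

\paragraph*{A given bound on the noise scale.}
Work on the event \eqref{eq:mom}. We show by induction that $\delta(w^k)\le\theta^k$ for $0\le k\le K$. For $k=0$ we have $\delta(0)\le\sigma^2/(2h^2)\le1$.

Assume the claim for some $k<K$. Lemma~\ref{lem:means} gives \eqref{eq:accuracy} with $\ell=\widehat\mu_{w^k}$, $r=H$ and $\eta=\eta_k$. The constant $C_0$ does not depend on $k$. For small $h$ we have $H^\beta\le\eta_k\le h=H^{5/4}$. By Lemma~\ref{lem:patch}, the set $\mathcal A_k$ satisfies the hypotheses of Proposition~\ref{prop:calibration} with
\[
\omega=C\eta_k/h=C\bigl(\theta^{k+1}+h^{4\beta/5-1}\bigr)\le\theta^{1/2}.
\]
Since $\beta\ge2$, we have $8\beta/5-2\ge\beta-9/10$. Also $\theta^K=h^{\beta-14/15}$, so $h^{\beta-9/10}=\theta^Kh^{1/30}$. Therefore
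\[
\delta(w^{k+1})\le C\bigl(\theta^{2k+2}+\theta^Kh^{1/30}\bigr)\le\theta^{k+1}
\]
for small $h$. This completes the induction.

At the end, $\delta(w^K)\le\theta^K=\theta h^{\beta-1}$. Lemma~\ref{lem:means} then gives \eqref{eq:accuracy} with $r=h$ and $\eta=h^\beta$. By Lemma~\ref{lem:patch}, the output is within $Ch^\beta$ of $\M$. The failure probability is at most $n^{-2\beta}$.

The algorithm computes at most $n^C$ medians. It solves $K$ linear programs of size at most $n^C$, each to accuracy $h^\beta\ge n^{-\beta}$. Its cost is therefore polynomial in $n$.

\paragraph*{Unknown noise scale.}
Run the algorithm with $\sigma_j=2^{-j}$ for $0\le j\le\lceil\beta\log_2n\rceil$. Let $\widehat{\mathcal P}_j$ be the outputs, and let $e_j=C\{S_n(\sigma_j)+\sigma_j^\beta\}$ be the error bounds just proved. The sequence $e_j$ is decreasing. Output $\widehat{\mathcal P}_{\hat\jmath}$, where $\hat\jmath$ is the largest $j$ such that
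\[
d_H(\widehat{\mathcal P}_j,\widehat{\mathcal P}_i)\le2e_i\quad\text{for all }i\le j .
\]

Let $j^*$ be the largest index with $\sigma_{j^*}\ge\sigma$. With probability at least $1-n^{-\beta}$, every run with $j\le j^*$ has error at most $e_j$. On that event $\hat\jmath\ge j^*$, and the selected output has error at most $3e_{j^*}$.

Either $\sigma_{j^*}\le2\sigma$, or $j^*$ is the last index and $\sigma_{j^*}\le n^{-\beta}$. In the second case $e_{j^*}\le C(\log n/n)^{\beta/d}$. Both cases give the stated bound. The bound in expectation follows because the loss is at most $2L$ and $n^{-\beta}\le S_n(\sigma)$. \qed

\subsection{Proof of the upper bound in Theorem~\ref{thm:dependent}}
\label{app:dependent}

Put $r=\max\{h,\sigma^{2/(\beta+1)}\}$, and output the centers of the patches that pass $\mathrm{Test}(\widehat E,r,r^\beta)$.

Let $\varphi$ be a patch function at scale $r$, and write $z=(X-a)/r$. For $0\le s\le1$, the decay of $\psi$ and the inequality $1+|z|\le(1+|z+s\xi/r|)(1+|\xi|/r)$ give
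\[
|\nabla\varphi(X+s\xi)|^2+\|\nabla^2\varphi(X+s\xi)\|
\le Cr^{-2}(1+|z|)^{-d-1}(1+|\xi|/r)^{d+1}.
\]
In model (C) we have $\E[|\xi|^2(1+|\xi|/r)^{d+1}\mid X]\le C\sigma^2$. Taylor's theorem, conditional centering and \eqref{eq:mass} therefore yield
\[
|\rho\varphi-\mu\varphi|\le C\sigma^2r^{d-2},\qquad
\|\varphi\|_{L^2(\rho)}\le\|\varphi\|_{L^2(\mu)}+C\sigma r^{d/2-1}.
\]
We have $\sigma^2\le r^{\beta+1}$ and $\gamma\sigma\le r^{\beta+d/2}$. Hence \eqref{eq:mom} implies \eqref{eq:accuracy} with $\eta=r^\beta$. By Lemma~\ref{lem:patch}, the error is at most
\[
Cr^\beta\le C\{S_n(\sigma)+\sigma^{2\beta/(\beta+1)}\}.
\]
The selection rule of Appendix~\ref{app:main}, applied with these error bounds, removes the need to know $\sigma$. \qed

\section{Proofs of the Lower Bounds}
\label{app:lower}

We use two base manifolds in $\R^{d+1}\subset\R^D$. One is the unit sphere. The other is a fixed smooth convex hypersurface $\M_0$ containing the flat face $[-1,1]^d\times\{0\}$. Let $\mu_0$ be the uniform law on $\M_0$, and let $f_0$ be its density.

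There are $L_0$ and $c_0>0$ with the following property. Take a measure on either base whose density is within a factor $2$ of the uniform one, and push it forward by a map that is $c_0$-close to the inclusion in $C^\beta$. The result belongs to $\mathcal G$ for every $L\ge L_0$.

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

We bound each of the three terms with its own noise law, and then use the law that corresponds to the largest term. For the first two terms we may assume that $n$ is large, since the minimax risk is nonincreasing in $n$.

\paragraph*{Bump perturbations.}
For small $s$, place $J\asymp s^{-d}$ disjoint cubes of side $s$ in $[-\frac12,\frac12]^d$. Let $b_j$ be a rescaled copy of a fixed smooth bump of height $1$, supported inside the $j$th cube. For $\varepsilon\in\{0,1\}^J$, let $\mu^\varepsilon$ be the image of $\mu_0$ under the map that raises the face by $cs^\beta\sum_j\varepsilon_jb_j$. For small $c$, these measures belong to $\mathcal G$. Distinct ones have supports at Hausdorff distance at least $c's^\beta$.

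\paragraph*{The first term.}
Take $\xi=0$, and choose $s$ so that $f_0s^d=\log n/(4n)$. Draw $\varepsilon$ uniformly at random. Each cube receives no observation with probability at least $n^{-1/2}$, and these events are pairwise negatively correlated. Since $Jn^{-1/2}\to\infty$, Chebyshev's inequality shows that some cube is empty with probability at least $1/2$.

Given the sample and the other bits, the bit of the first empty cube is still uniform. The Bayes risk is therefore at least $cs^\beta\asymp(\log n/n)^{\beta/d}$.

\paragraph*{The second term.}
Take $\xi\sim N(0,c\sigma^2I)$, with $c$ small enough that (I) holds. Consider $\varepsilon=0$ and the $J$ unit vectors. Couple the latent points through $\mu_0$. By convexity, the Kullback--Leibler divergence of each alternative from the null is at most $Cns^{2\beta+d}/\sigma^2$ for $n$ observations.

Choose $s^{2\beta+d}=c_2\sigma^2\log n/n$ with $c_2\le1$. Since $\sigma\le1$, we have $\log J\ge c\log n$, where $c$ does not depend on $c_2$. For small $c_2$, the divergence is at most $\frac1{16}\log J$. Fano's inequality \citep[Theorem~2.5]{tsybakov2009} gives risk at least $cs^\beta\asymp(\sigma^2\log n/n)^{\beta/(2\beta+d)}$.

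\paragraph*{The third term.}
Let $\xi$ have independent coordinates, each with density proportional to $\{\sin(y/s)/(y/s)\}^{2p}$, where $s=c\sigma$. For small $c$, (I) holds. The bound $|\sin\zeta/\zeta|\le Ce^{|\operatorname{Im}\zeta|}/(1+|\operatorname{Re}\zeta|)$ shows that the density $\nu$ of $\xi$ is entire and satisfies
\[
\int_{\R^D}|\nu(y+ib)|\,dy\le Ce^{C|b|/\sigma}\qquad(b\in\R^D).
\]

For an integer $k\ge1$, let $\mu^{0}$ be the image of the uniform law on the unit sphere under
\[
x\longmapsto\bigl\{1+ck^{-\beta}\operatorname{Re}(x_1+ix_2)^k\bigr\}x .
\]
For small $c$, this measure belongs to $\mathcal G$. Let $R_\vartheta$ be the rotation by the angle $\vartheta$ in the $(x_1,x_2)$-plane, and let $\mu^\vartheta$ be the image of $\mu^0$ under $R_\vartheta$. The family $\mu^\vartheta$ has period $2\pi/k$. Rotating by $\pi/k$ reverses the sign of the perturbation, so the supports of $\mu^0$ and $\mu^{\pi/k}$ are at distance at least $c'k^{-\beta}$.

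For a Borel set $S$, put
\[
G(\vartheta)=(\mu^\vartheta*\nu)(S)=\iint_S\nu(y-R_\vartheta x)\,dy\,d\mu^0(x).
\]
This function is entire and has period $2\pi/k$. It is bounded by $Ce^{C/\sigma}$ on the strip $|\operatorname{Im}\vartheta|\le1$. Shifting the contour shows that its Fourier coefficient at frequency $jk$ is at most $Ce^{C/\sigma-|j|k}$.

Take $k=\lceil C'/\sigma\rceil$ with $C'$ large. Then $|G(0)-G(\pi/k)|\le\frac12e^{-1/\sigma}$, uniformly in $S$. For $n\le e^{1/\sigma}$, the two sample laws are thus within total variation distance $1/2$. Le Cam's two-point bound gives risk at least $ck^{-\beta}\asymp\sigma^\beta$. \qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:dependent}}

The term $S_n(\sigma)$ follows from Theorem~\ref{thm:main}(ii), because (I) implies (C). For the last term we construct two models with the same law of $Y$. The classes increase with $\sigma$, so we may assume that $\sigma$ is small.

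Put $s=\sigma/2$ and $l=(s^2/c_3)^{1/(\beta+1)}$, where $c_3$ is a small constant. Then $s/l\to0$ as $\sigma\to0$. Let $\phi_0$ be a smooth cutoff with values in $[0,1]$, supported in $(-1,1)^d$ and equal to $1$ on $[-\frac12,\frac12]^d$. On the flat face define
\[
b(u)=s\,\phi_0(u)\sin(u_1/l),
\]
and set $b=0$ on the rest of $\M_0$.

In the first model, $X\sim\mu_0$ and $\xi=\pm\{b(X)e_1+se_{d+1}\}$, with an independent fair sign. This noise is conditionally centered and bounded by $\sigma$. The maps $u\mapsto u\pm b(u)e_1$ are diffeomorphisms of the face, equal to the identity near its boundary. Let $j_\pm$ be the Jacobians of their inverses. Observations that originate from the face lie on two sheets at heights $\pm s$, with densities $f_0j_\pm/2$ in the horizontal variable $y$.

In the variable $u/l$, each derivative of $b/l$ is $O(s/l)$. The inverse function theorem therefore gives
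\[
j_\pm=1\mp\partial_1b+O(s^2/l^2),\qquad
\|D^i(j_\pm-1)\|_\infty\le C(s/l)\,l^{-i}\quad(0\le i\le\beta).
\]

For the second model we keep the same $Y$. If $X$ is not on the face, set $X'=X$. Otherwise, let $y$ be the horizontal coordinate of $Y$, and set
\[
X'=(y,\bar g(y)),\qquad \bar g=s\,\frac{j_+-j_-}{j_++j_-}.
\]
Here $\bar g(y)$ is the conditional mean height of $Y$ given $y$, among observations that originate from the face. Thus $\xi'=Y-X'$ satisfies $\E[\xi'\mid X']=0$ and $|\xi'|\le2s=\sigma$.

The function $\bar g$ vanishes near the boundary of the face, and $\|\bar g\|_{C^\beta}\le Cs^2/l^{\beta+1}=Cc_3$. The horizontal density of $X'$ is $f_0(j_++j_-)/2$, which is within a factor $2$ of $f_0$. Hence the law of $X'$ belongs to $\mathcal G$ when $c_3$ is small.

Finally, $\bar g=-s\,\partial_1b+O(s^3/l^2)$, so $|\bar g(0)|\ge s^2/(2l)$ for small $\sigma$. The two manifolds are therefore at Hausdorff distance at least $cs^2/l\asymp\sigma^{2\beta/(\beta+1)}$. The observations have the same law in both models, so every estimator has risk at least half this distance in one of them. \qed

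\end{document}
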